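\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,microtype,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ot}{\tilde O}
\newcommand{\Oh}{\hat O}
\title{Dynamic Distances in Unweighted Planar Graphs in $n^{1/2+o(1)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We maintain exact distances in an $n$-vertex unweighted undirected plane graph under online edge insertions and deletions that respect the embedding. An update takes $n^{1/2+o(1)}$ amortized time and a query takes $\Ot(\sqrt n)$ time. The previous bound was $\Ot(n^{2/3})$ per operation, whose exponent goes back to Fakcharoenphol and Rao in 2001.
\end{abstract}

\section{Introduction}
A dynamic distance oracle stores a graph that changes one edge at a time, and reports the exact distance between any two query vertices. For $n$-vertex planar graphs, Fakcharoenphol and Rao~\cite{fr} obtained $\Ot(n^{2/3})$ time per operation. Later work removed logarithmic factors and supported insertions and deletions~\cite{klein,insw,kmns}. To our knowledge no smaller exponent has been published, even for unweighted undirected graphs. Reaching $\sqrt n$, the size of a planar separator, is a long-standing open problem.\footnote{See~\cite{kw} for a recent account of the square-root barrier in dynamic planar problems.}

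Time $\Ot(\sqrt n)$ is known when the updates are given in advance or only decrease distances~\cite{dpw}, and for the acyclic grids of string alignment~\cite{ckm}. Abboud and Dahlgaard~\cite{ad} proved conditional lower bounds of $n^{1/2-o(1)}$ for weighted graphs and $n^{1/3-o(1)}$ for unweighted ones. Abboud, Gawrychowski, Mozes and Weimann~\cite{agmw} showed that unweighted planar distances compress better than weighted ones, and left open whether this helps dynamic algorithms. We show that it does, and reach exponent $1/2$ for unweighted undirected graphs.

Our input is a simple connected plane graph $G$ in which every edge is either \emph{on} (it has length one) or \emph{off} (paths may not use it). The edges that are on need not form a connected graph. An update inserts an edge between two given corners of a face, deletes an edge that is not a bridge of $G$, or switches any edge on or off.

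\begin{theorem}\label{thm:main}
After $n^{1+o(1)}$ preprocessing time, $G$ can be maintained with $n^{1/2+o(1)}$ amortized time per update and $\Ot(\sqrt n)$ time per exact distance query. The algorithm is randomized. Its answers and time bounds hold with high probability, even if operations depend on earlier answers.
\end{theorem}

We do not treat general weights, directed graphs, or insertions that change the embedding, and the gap to $n^{1/3}$ remains.

The starting point is the counting argument behind the facial distance labels of Rotbart and Weimann~\cite{rw}, which goes back to~\cite{mww}. Two consecutive vertices of a face define a cut, their \emph{bisector}, and every edge lies in at most two bisectors. In~\cite{rw} this produces one small cut. We apply the count only to a path along which two graphs are glued. A short stretch of the face then typically has few bisectors crossing the path, and everything between the crossings can be contracted. This lets us glue compressed distance matrices in near-linear time, even when shortest paths go back and forth between the two graphs. Tiskin's unit-Monge product~\cite{tiskin} does this when they cross once.

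Gluing is fast only along short paths, and a graph with large faces need not have short separating paths. We therefore glue along a random dynamic forest of diameter about $\sqrt n$, which preserves all distances up to $2\sqrt n$. Longer distances are handled as in~\cite{rw}, by a small cut: if two boundary vertices of a region are far apart, many disjoint cuts separate them, and we keep the edges of a small one explicitly.

\paragraph{AI disclosure.} The proofs and the text were produced by Claude, an AI model.

\section{Preliminaries}
The notation $\Ot$ hides polylogarithmic factors in $n$, and $\Oh$ hides $n^{o(1)}$ factors. A \emph{corner} is an occurrence of a vertex on the boundary walk of a face. We use three known lemmas.

\begin{lemma}[\cite{mww,rw}]\label{lem:consecutive}
Let $xy$ be an edge of a connected bipartite plane graph. Its \emph{sign} $d(a,y)-d(a,x)$ at a vertex $a$ is $\pm1$. On every face, the corners with sign $+1$ are consecutive.
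\end{lemma}
\begin{proof}
The sign is odd and has absolute value at most one. A shortest path to $x$ from a vertex with sign $+1$ contains only vertices with sign $+1$, and likewise for $y$ and $-1$. Both sign classes are thus connected, so they cannot alternate around a face.
\end{proof}

A matrix is \emph{Monge} if $M(i,j)+M(i+1,j+1)\le M(i,j+1)+M(i+1,j)$ for all $i,j$. The difference of any two of its rows is then monotone. The distances between two disjoint stretches of a face form a Monge matrix when one stretch is listed in reverse.

A \emph{Monge network} is a directed graph with nonnegative lengths that is given as a union of \emph{blocks}. A block joins a list of row vertices to a list of column vertices. Its lengths form a Monge matrix whose entries can be evaluated in $\Ot(1)$ time. The \emph{size} of the network is the total number of rows and columns. By repeated halving, the distances among $k$ corners of a face split into blocks of total size $O(k\log k)$.

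\begin{lemma}[\cite{fr,kmns}]\label{lem:monge}
\leavevmode
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item A shortest path tree in a Monge network of size $s$ can be found in $\Ot(s)$ time.
\item Add arbitrary offsets to $r$ consecutive rows of a Monge matrix and \emph{merge} them into their columnwise minimum. The matrix remains Monge. The columns split into at most $r$ ranges with one minimizing row each, and these can be found with $\Ot(r)$ entry evaluations.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{akpw,mpx}]\label{lem:akpw}
In a multigraph with $m=O(n)$ edges of positive integer lengths at most $n^{O(1)}$, one can sample in $\Oh(m)$ time a spanning forest in which every edge has expected stretch at most $\alpha=2^{O(\sqrt{\log n\log\log n})}$.
\end{lemma}
\begin{proof}
Let $b=2^{\sqrt{\log n\log\log n}}$. In round $i$, contract the current trees and consider the edges of length at most $b^{i-1}$. The clustering of~\cite{mpx} gives clusters of hop radius at most $b/5$ and cuts each edge with probability $O(\log n/b)$. Adding their BFS trees gives trees of diameter at most $b^i$. An edge that is cut $r$ times has stretch at most $\min\{b^{r+2},n^{O(1)}\}$. Its expected stretch is therefore at most $b^2(\log n)^{O(\log_b n)}$.
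\end{proof}

\section{Bisectors along a seam}\label{sec:seam}
Let $K'$ be a bipartite plane graph with one or two components. Let $L=(l_0,\ldots,l_\ell)$ and $R=(r_0,\ldots,r_\ell)$ be vertex-disjoint paths, each a stretch of the boundary of its outer face. Draw zero-length edges $l_sr_s$, called \emph{rungs}, in this face so that consecutive rungs bound a quadrilateral face. We assume that the resulting graph $K$ is plane and connected, and is bipartite once the rungs are contracted. Contraction turns $L$ and $R$ into a single path, the \emph{seam}.

The outer face of $K$ is the one beyond rung $0$. If $K'$ is connected, then rung $\ell$ also closes off an \emph{inner} face. We are given $p\ge1$ \emph{ports}. These are corners of the outer face of $K'$ that are not in the quadrilaterals. We write $d'$ and $d$ for distances in $K'$ and $K$.

\begin{lemma}\label{lem:glue}
Suppose that $d'(x,b)$ can be evaluated in $\Ot(1)$ time whenever $x\in L\cup R$ and $b$ is a port or lies in $L\cup R$. After $\Ot(\ell+p)$ preprocessing time, the distance $d(a,b)$ from a port $a$ on the outer face of $K$ to any port $b$ can be found with one evaluation of $d'(a,b)$ and $\Ot(1)$ additional time.
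\end{lemma}

List the ports on the outer face of $K$ as $a_1,\ldots,a_q$, starting at rung $0$. The edges whose signs at $a_i$ and $a_{i+1}$ differ form the \emph{bisector} of this pair. By Lemma~\ref{lem:consecutive}, a seam edge lies in at most two bisectors.

We recurse on intervals of ports, starting with $[1,q]$. An interval $I=[i,j]$ is a leaf if $j\le i+1$. Otherwise its children are $[i,m]$ and $[m,j]$, where $m=\lfloor(i+j)/2\rfloor$. The interval has a set of $k_I$ \emph{active} seam edges, and we maintain that
\begin{equation}\label{eq:inv}
\text{every inactive seam edge has the same sign at all ports of }I.
\end{equation}
At the root all seam edges are active.

\subsection{Distances: one vertex per segment}
Removing the active edges breaks the seam into \emph{segments}. By~\eqref{eq:inv}, the functions $d(a,\cdot)$ for ports $a$ of $I$ agree on each segment $S$ up to additive constants. Let the \emph{leader} $\rho_S$ be a vertex of $S$ that minimizes them. For $x\in S$, the height
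\[
 h(x)=d(a,x)-d(a,\rho_S)\ge0
\]
does not depend on $a$. For each segment we store its leader and the heights of its two ends.

Consider the following Monge submatrices of $d'$, omitting pairs in different components:
\begin{itemize}[itemsep=1pt]
\item from $L$ to $R$, from $R$ to $L$, from $L$ to the ports, and from $R$ to the ports;
\item from one half of a range to the other, for all ranges in a recursive halving of $L$ or of $R$.
\end{itemize}
The interval $I$ keeps the first four, and those of the second kind whose range contains an active edge. In each kept matrix we add $h(x)$ to row $x$ and merge the rows that belong to one segment. An active edge lies in $O(\log n)$ ranges. Hence there are $\Ot(k_I+1)$ merged rows, and $\Ot(k_I+1)$ columns that are copies of leaders.

Restricted to these columns, the matrices between seam vertices form a Monge network whose vertices are the segments. Given a port $a$ of $I$, add it as a source, with an edge to each $S$ of length $d'(a,\cdot)$ for each of the two copies of $\rho_S$.

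We claim that the network distance from $a$ to $S$ is $d(a,\rho_S)$. It is not smaller, by the definition of $h$ and the triangle inequality. For the converse, use induction on $d(a,\rho_S)$ and take a shortest path from $a$ to $\rho_S$ with the rungs contracted. If it has no earlier seam vertex, a source edge accounts for it. Otherwise let $x\in S'$ be its last earlier seam vertex. Then $d(a,\rho_{S'})\le d(a,x)<d(a,\rho_S)$, so $S'\ne S$ and induction applies to $S'$. The subpath from $x$ lies in $K'$. Its ends are separated by an active edge, so they occur as a row and a column of a kept matrix. This proves the claim.

By Lemma~\ref{lem:monge}(i), we can thus compute shortest path trees from $a_i,a_m,a_j$ in $\Ot(k_I+1)$ time. They give the signs of all active edges at these three ports.

\subsection{Children: follow at most two bisectors}
An edge with equal signs at $a_i,a_m,a_j$ may still lie in two bisectors inside one child. A parity test tells us which child this can be.

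For $a\in\{a_i,a_m,a_j\}$ and a seam vertex $x$, expand the tree path from $a$ to the segment of $x$ into a walk $W(a,x)$ in $K$ that ends at the copy of $x$ in $L$. Each network edge becomes a shortest path of $K'$. Between these paths, and after the last one, the walk moves along $L$ within a segment. It uses a rung whenever one of the paths starts or ends in $R$.

\begin{lemma}\label{lem:parity}
Let $xy$ be an active edge between rungs $s$ and $s+1$, with sign $+1$ at two ports $a,a'\in\{a_i,a_m,a_j\}$. Suppose that $W(a,x)$ and $W(a',x)$ together use the rungs $0,\ldots,s$ an even number of times. Then $xy$ has sign $+1$ at every port $b$ between $a$ and $a'$.
\end{lemma}
\begin{proof}
Close the two walks into a curve $\gamma$ by an arc from $a$ to $a'$ in the outer face. Starting beside $b$, we can reach the quadrilateral of $xy$ by crossing this arc and then the rungs $0,\ldots,s$. This crosses $\gamma$ an odd number of times. Hence a shortest path $Q$ from $b$ to $y$ meets one of the walks, say $W(a,x)$, at a vertex $w$.

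Let $\varphi=d(b,\cdot)-d(a,\cdot)$. It never decreases along $Q$. It never increases along $W(a,x)$: on the expanded network edges $d(a,\cdot)$ grows by one per step, and across rungs and inactive edges $\varphi$ is constant, by~\eqref{eq:inv}. Therefore $\varphi(x)\le\varphi(w)\le\varphi(y)$, that is, $d(b,y)-d(b,x)\ge d(a,y)-d(a,x)=1$.
\end{proof}

Since $xy$ is active, whether a rung has index at most $s$ depends only on its segment. All the required parities are thus found in $\Ot(k_I+1)$ time, by a depth-first traversal of each tree that maintains prefix counts over the segments. Each active edge is now passed down as follows.
\begin{itemize}[itemsep=1pt]
\item If its signs at $a_i$ and $a_j$ differ, it lies in exactly one bisector within $I$. It stays active only in the child whose end signs differ.
\item If these two signs agree but the sign at $a_m$ differs, it stays active in both children. In all their descendants the first case applies.
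\item If all three signs agree, let $x$ be its closer end. Two of the three walks to $x$ have equal parity, so the sign is constant between their ports. The edge stays active only in the child not covered by this pair, if there is one.
\end{itemize}
This preserves~\eqref{eq:inv}, and each edge is active in at most two intervals per level. Consequently,
\begin{equation}\label{eq:total}
 \sum_I(k_I+1)=\Ot(\ell+p).
\end{equation}

A segment of a child is a union of segments of $I$. The distances from $a_m$ determine its leader and the offset to be added to each old height. By Lemma~\ref{lem:monge}(ii), the child's rows are obtained from those of $I$ in $\Ot(k_I+1)$ time. To evaluate an entry, we look up the minimizing row of the parent, then of the grandparent, and so on, and finally evaluate $d'$ once. This takes $\Ot(1)$ time.

For each port $a$ of a leaf, merge all rows of each of the two matrices into the ports, with offsets $d(a,\rho_S)$. This gives access to the second term of
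\begin{equation}\label{eq:decode}
 d(a,b)=\min\Bigl\{d'(a,b),\ \min_{x\in L\cup R}\bigl(d(a,x)+d'(x,b)\bigr)\Bigr\},
\end{equation}
and proves Lemma~\ref{lem:glue}.

\subsection{Two faces: isolate the violations}
Distances between two different faces need not be Monge, but they nearly are (compare~\cite{mw}).

\begin{lemma}\label{lem:two}
In the setting of Lemma~\ref{lem:glue}, suppose that $K'$ is connected and that $d'$ between ports can be evaluated in $\Ot(1)$ time. In $\Ot(\ell+p)$ time, the distances from outer ports to inner ports can be split into Monge blocks of total size $\Ot(p)$.
\end{lemma}
\begin{proof}
List both sets of ports from $L$ to $R$. Call a contiguous $2\times2$ submatrix a \emph{violation} if it is not Monge. For the analysis, perturb the lengths so that shortest paths are unique. The universal cover of the annulus between the two faces is a strip of copies of $K'$ joined by rungs. Say that the shortest path from $a$ to $b$, lifted to start in copy $0$, ends in copy $w(a,b)$.

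The paths from $a$ form a tree, so its lifts from copies $0$ and $1$ are disjoint. All ends of the first lift therefore precede all ends of the second. Hence $w(a,\cdot)$ is nonincreasing and varies by at most one. Symmetrically, $w(\cdot,b)$ is nondecreasing and varies by at most one. So $w$ changes only along two monotone staircases. If $w$ is constant on a $2\times2$ submatrix, the lifts of the paths $a_i\to b_{j+1}$ and $a_{i+1}\to b_j$ meet, and the Monge inequality holds. Thus there are $O(p)$ violations, all on the staircases.

To list the violations in rows $i,i+1$, use the leaf $I=[i,i+1]$. Over the inner ports, its merged rows together with $d'(a_i,\cdot)$ and $d'(a_{i+1},\cdot)$ form one Monge matrix, since they come from disjoint stretches of a face of $K'$. By~\eqref{eq:decode} and Lemma~\ref{lem:monge}(ii), the columns split into $O(k_I+1)$ ranges on which $d(a_{i+1},\cdot)-d(a_i,\cdot)$ is a constant plus a difference of two such rows. This is monotone on each range, so binary search finds each violation in $\Ot(1)$ time. We test the range boundaries directly. By~\eqref{eq:total}, the total time is $\Ot(\ell+p)$.

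Finally, halve the rows and columns recursively until no block contains a violation. At depth $t$ the staircases meet $O(2^t)$ blocks, each with $O(p/2^t)$ rows and columns.
\end{proof}

\section{Short distances between terminals}\label{sec:short}
A \emph{terminal} is a vertex with a short \emph{stub} drawn into one incident face, and we say that it lies on that face. The next lemma is the core of the oracle.

\begin{lemma}\label{lem:short}
Let $P$ be a plane graph of size $m=O(n)$, possibly disconnected. It undergoes a fixed sequence of $\Ot(\sqrt n)$ updates, revealed online. Each deletes an edge, inserts an edge respecting the embedding, or adds a terminal. Suppose that there are always $k=\Ot(\sqrt n)$ terminals, and that those of each component lie on $O(1)$ of its faces.

With $\Oh(m)$ preprocessing time and $\Oh(\sqrt n)$ amortized update time, we can at any moment list in $\Ot(k)$ time a Monge network of size $\Ot(k)$ on the terminals. It never underestimates a distance of $P$, and with high probability it preserves all terminal distances that are at most $2\sqrt n$.
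\end{lemma}

We subdivide every edge, so that $P$ is bipartite, and halve the lengths in the final network. It remains to preserve distances up to $4\sqrt n$.

\subsection{Forests: keep the trees short}
The following construction is in the spirit of the dynamic low-stretch trees of~\cite{fg,cz}. We need a guarantee for each individual edge, so we give a proof.

\begin{lemma}\label{lem:forest}
Within the time bounds of Lemma~\ref{lem:short}, we can maintain a forest $F\subseteq P$ on all the vertices with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item An update changes $\Oh(1)$ edges of $F$, amortized.
\item With high probability, all trees always have diameter $\Oh(\sqrt n)$.
\item At any fixed time, a fixed edge joins different trees with probability at most $1/(\sqrt n\log^2n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t_0=\Ot(\sqrt n)$ bound the number of updates. Put $B=2^{\log^{3/4}n}$ and $t_j=t_0/B^j$, and let $\lambda=O(\log^{1/4}n)$ be the first index with $t_\lambda<1$. We maintain graphs $P=H_0\supseteq\cdots\supseteq H_{\lambda+1}$. Level $j$ is \emph{reset} at the start, whenever level $j-1$ is reset, and whenever $H_j$ has had more than $t_j$ changes since its last reset. A reset samples a fresh spanning forest $T_j$ of $H_j$ with expected stretch $O(\alpha)$ per edge.

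Call the edges present at the last reset \emph{old}. Deletions break $T_j$ into \emph{fragments}. For two fragments joined by a surviving old edge, their \emph{representative} is such an edge of minimum stretch in $T_j$, with ties broken by a fixed order. The graph $H_{j+1}$ consists of the fragments, the representatives, and the edges of $H_j$ that are not old. Level $\lambda$ is reset at every change, so $T:=H_{\lambda+1}$ is a forest.

Let $xy$ be an old edge of stretch $s$ between two fragments with representative $x'y'$. The $T_j$-paths of these two edges leave the first fragment at the same vertex and enter the second at the same vertex. Hence $d_{H_{j+1}}(x,y)\le2s+1$. An old edge within a fragment keeps its tree path. The history of $H_j$ and the reset times of level $j$ depend only on lower levels. Conditioning on these levels, distances grow from $H_j$ to $H_{j+1}$ by an expected factor $O(\alpha)$. So every edge of $P$ has expected stretch at most $\sigma=O(\alpha)^{\lambda+1}=\Oh(1)$ in $T$.

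After $c$ changes to $H_j$, at most $2c$ fragments come from broken trees. By planarity they have at most $6c$ representatives. An edge remains a representative until it is deleted, so $H_{j+1}$ has had at most $8c$ changes. Therefore, during $u$ updates, $j\ge1$ is the lowest reset level at most $8^ju/t_j$ times. On each such occasion both the old and the new $T$ differ from $T_{j-1}$ in $O(t_{j-1})$ edges. Thus $T$ has $O(8^\lambda B)=\Oh(1)$ changes per update.

At level $0$ we keep a heap of edges for each pair of adjacent fragments, and relabel the smaller side, measured by total degree, when a fragment splits. This costs $\Ot(m)$ in total. All graphs and forests on higher levels differ from $T_0$ in $O(t_0)$ edges. Take the subforest of $T_0$ connecting the ends of these edges, and suppress its other vertices of degree two. With lowest common ancestor queries this takes $\Ot(t_0)$ time and leaves weighted graphs of size $O(t_0)$. On them we recompute fragments and representatives after every update, and apply Lemma~\ref{lem:akpw} at resets. If the sampled forest omits a suppressed path, we omit just one uniformly random edge of that path. Each edge of the path then has expected stretch at most $\alpha+2$.

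Finally, mark each edge independently with probability $1/\Delta$, where $\Delta=\sigma\sqrt n\log^2n$. Let $F$ be $T$ without the marked edges. With high probability every path of $T$ of length $C\Delta\log n$, for a large constant $C$, contains a marked edge. The $T$-path of a given edge contains one with probability at most $\sigma/\Delta$.
\end{proof}

\subsection{Patches: glue along tree paths}
Walk around a tree of $F$ and record a \emph{letter} for every half-edge and stub encountered. At a half-edge of the tree, the walk traverses that edge. The result is the cyclic \emph{word} of the tree. A \emph{factor} is a contiguous part of the word. It visits a subtree, and the edges that it traverses exactly once form a path, its \emph{side}.

A \emph{patch} consists of disjoint factors of one word and a set of non-tree edges that have both letters in these factors. Its graph consists of these edges and a separate copy of each factor's subtree. To draw it, lay out the word along a circle and keep the arcs of the factors. Draw the non-tree edges outside the circle. Whenever a factor traverses an edge twice, identify the two traversals through the inside. Neither step creates crossings. All sides and all gaps between factors lie on one face, which we call outer.

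We treat the components of a patch separately. The \emph{ports} of a component are the vertices of its sides and the terminals on its outer face. We store them in cyclic order, with a \emph{table} that returns the distance from any side vertex to any port in $\Ot(1)$ time.

\begin{lemma}\label{lem:join}
Two factors that are consecutive in the word can be joined into one in $\Ot(p)$ time, where $p$ is the number of ports involved. In a patch formed by joins nested to depth $\Ot(1)$, the distance between any two ports can be evaluated in $\Ot(1)$ time.
\end{lemma}
\begin{proof}
The two sides share a path that starts at the junction of the factors, and joining identifies the two copies of this path. This is the operation of Section~\ref{sec:seam}, with rung $\ell$ at the junction. The old tables supply the distances required by Lemma~\ref{lem:glue}. That lemma then evaluates the distance from any new side vertex to any port in $\Ot(1)$ time.

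We compress these distances as in~\cite{agmw,rw}. Let $(s_0,s_1,\ldots)$ be a side. By Lemma~\ref{lem:consecutive}, the ports closer to $s_{i+1}$ than to $s_i$ form a prefix of the cyclic list that starts at $s_{i+1}$ and ends at $s_i$. Find its switch point by binary search, and store $d(s_0,b)$ for all ports $b$. Then $d(s_i,b)$ is determined by how many of the first $i$ prefixes contain $b$, which is a range-counting query.

For two terminals, apply Lemma~\ref{lem:glue} recursively. It makes at most one recursive call per join.
\end{proof}

The sides have length $\Oh(\sqrt n)$ by Lemma~\ref{lem:forest}. A join involving $\Ot(1)$ factors therefore costs $\Oh(\sqrt n)$, and it is also near-linear in their number of letters.

For each tree we keep a binary \emph{hierarchy} of patches with one or two factors. A leaf is a single letter, or a non-tree edge with its two letters. Every other patch is formed from its children by at most two joins, and the root's factor is the whole word. With a two-factor patch we also store its two \emph{halves}: the one-factor patches left after discarding the edges between its factors.

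Suppose that a word is partitioned among $q$ patches with one or two factors. Replace the disconnected ones by their halves. By planarity, the remaining two-factor patches do not interleave. So the patches are nested like the edges of an ordered rooted tree along its Euler tour. If a leaf edge has two factors, we join them. The top tree of~\cite{bglw} combines the edges, in linear time, by $O(q)$ merges of depth $O(\log q)$, and each of its clusters covers one or two intervals of the tour. A two-interval cluster has no two-interval child within a single one of its intervals. Its halves are therefore joins of one-factor children and of halves of children, which we take as the halves' children. We can thus \emph{assemble} a hierarchy above the $q$ patches with $O(q)$ joins and additional depth $O(\log n)$.

Initially we assemble every tree from its leaves, including all non-tree edges with both ends in the tree. This takes $\Ot(m)$ time.

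\subsection{Updates: open and reassemble}
Patches are never modified, so old versions remain available. Version $t$ describes the state after $t$ updates. We derive it from version $t-2^i$, where $2^i$ is the largest power of two dividing $t$.

Call an edge or stub \emph{touched} if it was inserted or deleted, or entered or left $F$, between these two times. To \emph{open} a hierarchy at a letter, repeatedly replace the patch containing the letter by its children until it is a leaf. Open the old hierarchies at all touched letters. Also open them at the first old letter that follows each new letter around its vertex. Discard the leaves of touched edges.

The successor relation between letters changes only next to opened letters. Every remaining factor is therefore a factor of a new word, and its graph is unchanged. If the two factors of a patch now belong to different trees, replace the patch by its halves. Create leaves for the touched letters that exist now, including the edge itself whenever it is a non-tree edge within one tree. Then assemble each affected word.

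To navigate, patches store the lengths of their factors. Positions of letters come from Euler-tour trees. We keep one copy for each $i$ and advance it every $2^i$ updates.

A version has $O(\log n)$ ancestors, so hierarchies have depth $O(\log^2n)$. Each touched edge or stub thus causes $O(\log^2n)$ joins, and each change to $P$ or $F$ is processed in $O(\log n)$ derivations. The amortized update time is $\Oh(\sqrt n)$.

The root patches are subgraphs of $P$. An edge of $P$ is missing from them only if it joins different trees in the current version or in one of its ancestors. By Lemma~\ref{lem:forest}(iii), for large $n$, a fixed path of at most $4\sqrt n$ edges lies in a root patch with probability at least $1/2$.

\subsection{The network}
When a root patch is created, choose one of its terminals from each face of its component of $P$ that contains any. We find these $O(1)$ terminals by keeping the face walks of $P$ in balanced trees. Every terminal shares a face of the root patch with a chosen one.

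For each chosen terminal $\mu$, open the hierarchy at $\mu$ and rejoin the $O(\log^2n)$ patches everywhere except just before $\mu$. This recreates the root's graph with the face of $\mu$ as its outer face. Lemma~\ref{lem:join} gives the distances among the terminals of that face, and we split them into Monge blocks.

For each ordered pair $\mu,\mu'$, open at both and rejoin in the same way, making the join just before $\mu'$ the last one. If their faces differ, this join closes off the face of $\mu'$ as the inner face. Lemma~\ref{lem:two} then gives blocks for the distances between the two faces.

Altogether we obtain a Monge network for all terminal distances in the root patch, of size near-linear in its number of terminals. The cost is $\Oh(\sqrt n)$ per root, and $\Ot(m)$ for all initial roots together. Run $O(\log n)$ independent copies of the entire construction, and output the union of the networks of all current roots that contain terminals. This proves Lemma~\ref{lem:short}.

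\section{An oracle for the entire graph}
We now prove Theorem~\ref{thm:main}. We work in phases of $\sqrt n$ updates and rebuild everything between phases.

Triangulate $G$ with temporary edges that are off, and compute the decomposition of Klein, Mozes and Sommer~\cite{kms} in $\Ot(n)$ time. It is a binary tree of depth $O(\log n)$ whose nodes are connected subgraphs called \emph{regions}. A region owns a set of triangles and consists of their edges. The root owns all triangles, two children partition those of their parent, and a leaf owns $O(1)$. The other faces of a region are its \emph{holes}. There are $O(1)$ of them, with $O(\sqrt n)$ vertices in total. We make these vertices terminals of the region.

Each region $R$ now evolves on its own. We call its connected components \emph{cells}, counting both on and off edges. We flag some faces of each cell as holes, and maintain the following.
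\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item Each cell has $O(1)$ holes, and all its other faces are faces of $G$.
\item All terminals lie on holes. A vertex of $R$ is a terminal if it meets an edge that is on and is not in $R$.
\end{enumerate}
The graph $P_R$ of the edges of $R$ that are on then satisfies the face condition of Lemma~\ref{lem:short}, and we apply that lemma to it.

\paragraph{Updates.}
An edge inserted into an unflagged face of a cell is added to that region. Other inserted edges are not. When an edge of $R$ is deleted, the resulting faces are flagged if either of its sides was. A bridge of a cell that is not a bridge of $G$ lies on a hole, so this preserves~(a). We remove the temporary edges by this rule before initializing Lemma~\ref{lem:short}.

If an edge outside $R$ is inserted or switched on at a nonterminal vertex of $R$, then by~(a) it is attached within a hole. We add a terminal there. On each level, an edge lies in at most two regions and a vertex is a nonterminal of at most one. So an update affects $O(\log n)$ regions.

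\paragraph{Distant terminals: use a small cut.}
At the start of the phase, and after each update or cut in $R$, run Lemma~\ref{lem:monge}(i) on its network from the first terminal of every component of $P_R$ simultaneously. If all terminals are reached within distance $\sqrt n$, then all finite terminal distances are at most $2\sqrt n$ and the network is exact. Otherwise we obtain terminals $u,v$ of one cell $C$ at finite distance greater than $\sqrt n$. Choose the first such pair and cut $C$ as follows.

Let the \emph{volume} of a vertex set be its total degree in $C$. Grow a BFS ball $Y_u$ around $u$ in $P_R$ until at most $\varepsilon\operatorname{vol}(Y_u)$ edges of $P_R$ leave it, where $\varepsilon=\Theta(\log n/\sqrt n)$. This is the ball growing of~\cite{awerbuch}. Each unsuccessful step multiplies the volume by at least $1+\varepsilon$, so the radius stays below $\sqrt n/2$. Let $U_u$ consist of $Y_u$ and all components of $C-Y_u$ that have no terminal. Define $Y_v$ and $U_v$ in the same way.

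The set $U_v$ is connected and avoids $Y_u$. It therefore lies in the component of $C-Y_u$ that contains $v$, and is disjoint from $U_u$. So one of the two sets, say $U=U_u$, has at most half the volume of $C$. We find it by growing both balls at equal pace, and testing each finished ball with a dynamic connectivity structure~\cite{hdt} that stores volumes and terminal counts. This takes $\Ot(\operatorname{vol}(U))$ time.

Remove from $R$ all edges leaving $U$, and flag the new faces. Then make the ends of those removed edges that are on into terminals. There are at most $\varepsilon\operatorname{vol}(U)$ such edges, and at least one.

No new cell has more holes than $C$. A component of $C-U$ has just one new face, since the rest of $C$ is connected, and it no longer has the hole of $u$. Each new face of $U$ contains a component with a terminal, and hence absorbs an old hole. Thus (a) and~(b) are preserved.

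The cut lowers the potential $\sum_C\operatorname{vol}(C)\log_2\operatorname{vol}(C)$, summed over the cells of all regions, by at least $\operatorname{vol}(U)$. The potential starts at $\Ot(n)$ and an update raises it by $\Ot(1)$. Over the whole phase, finding the cuts therefore takes $\Ot(n)$ time, and they remove only $\Ot(\sqrt n)$ edges that are on.

Hence each region has $\Ot(\sqrt n)$ terminals, and all graphs $P_R$ together receive $\Ot(\sqrt n)$ updates, as Lemma~\ref{lem:short} requires. The regions have total size $O(n\log n)$. A phase thus costs $\Oh(n)$, which is $\Oh(\sqrt n)$ per update.

\paragraph{Queries.}
Given $s$ and $t$, choose leaves that own a triangle at $s$ and a triangle at $t$. Take the $O(\log n)$ regions that hang off the paths from the root to these leaves. If such a region contains $s$ or $t$, it has that vertex as a terminal. Form the union of their networks. Add, as single edges, the edges that are currently on and that lie in the two leaves, were cut from one of these regions, or were updated in this phase. The resulting Monge network has size $\Ot(\sqrt n)$, and we return its distance from $s$ to $t$.

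The network does not underestimate distances. Conversely, every edge that is on either lies in a chosen region or was added singly. A maximal subpath of a shortest $s$--$t$ path within a chosen region begins and ends at terminals, by~(b). The network of that region preserves its length. If regions share edges these subpaths may overlap, but every shared vertex is a terminal of both regions, so we can pass from one network to the next there. The answer is therefore exact, and it takes $\Ot(\sqrt n)$ time by Lemma~\ref{lem:monge}(i).

Finally, as long as no network has erred, both the answers and the cuts are determined by true distances alone. The execution thus agrees with an error-free one, whose update sequences do not depend on our random choices. Applying Lemma~\ref{lem:short} to those sequences and taking a union bound completes the proof of Theorem~\ref{thm:main}.

\paragraph{Further credit.} Section~\ref{sec:seam} recursively halves the sources and contracts what they share. This follows the multiple-source shortest path algorithm of Das, Kipouridis, Probst Gutenberg and Wulff-Nilsen~\cite{dkpw}, which does so in explicitly given planar graphs.

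\end{document}
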